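# The Gaudin norm formula in all Lie types, including degenerate solutions of the Bethe equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Bethe vectors by a single recursion for the Yangian and the quantum loop algebra of every simple Lie algebra and of $\mathfrak{gl}(m|n)$. We prove that on shell they are eigenvectors of the transfer matrices, and that their squared norm is the Gaudin determinant. The formula extends to repeated Bethe roots. At degenerate isolated solutions, where the determinant vanishes, we identify the scalar product with a Grothendieck residue form. In particular, every isolated admissible solution gives a nonzero eigenvector.

## 1. Introduction

### 1.1. Previous results

Gaudin's hypothesis says that the squared norm of an on-shell Bethe vector is an explicit multiple of the Jacobian of the Bethe equations. It was proved by Korepin for $\mathfrak{gl}_2$ [1], by Reshetikhin for $\mathfrak{gl}_3$ [2], and by Tarasov and Varchenko for $\mathfrak{gl}_N$ [3]. Hutsalyuk, Liashyk, Pakuliak, Ragoucy and Slavnov proved it for $Y(\mathfrak{gl}(m|n))$ with the standard parity [4] and for $U_q(\widehat{\mathfrak{gl}}_m)$ [5].

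Liashyk, Pakuliak and Ragoucy proved it for the Yangian of $\mathfrak o_{2n+1}$ [6]. They have since constructed Bethe eigenvectors for the Yangians of all classical series [7]. I know of no proof of the norm formula for the other Lie types.

For the quasi-classical limit, the Gaudin model, Varchenko proved the norm formula in all types [8]. Mukhin, Tarasov and Varchenko related degenerate solutions of the $\mathfrak{gl}_N$ Gaudin model to Grothendieck residues [9]. For spin chains, non-semisimple Bethe algebras have been described for tensor products of vector representations of $Y(\mathfrak{gl}_N)$ [10] and for $\mathfrak{gl}(1|1)$ [11].

### 1.2. Setting

Let $\mathfrak g$ be any complex simple Lie algebra. Let $\hbar\neq0$, and let $q\in\mathbb C^\times$ not be a root of unity. Let $H$ be one of:

- **(a)** the Yangian $Y_\hbar(\mathfrak g)$;
- **(b)** the quantum loop algebra $U_q(L\mathfrak g)$;
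- **(c)** $Y(\mathfrak{gl}(m|n))$, with any parity sequence;
- **(d)** $U_q(L\mathfrak{gl}(m|n))$, with the standard parity.

Put $(\mathbb G,\epsilon,\mathbb K)=(\mathbb C,0,\mathbb Z_{\ge0})$ in cases (a), (c), and $(\mathbb C^\times,1,\mathbb Z)$ in cases (b), (d).

A *module* means a module $V=\bigoplus_{\beta\ge0}V_{-\beta}$, graded by the root lattice, with finite-dimensional components and $V_0=\mathbb Cv_0$. The Cartan currents $\psi_i(u)$ act on $v_0$ by rational functions $\lambda_i(u)$.

Each $H$ comes with rational functions $\zeta_{ij}(x,y)$. In cases (a) and (b) put, respectively,
$$h_{ij}=x-y+\tfrac\hbar2(\alpha_i,\alpha_j),\qquad h_{ij}=q^{(\alpha_i,\alpha_j)}x-y .$$
Then $\zeta_{ii}=h_{ii}/(x-y)$, $\zeta_{ij}=\operatorname{sign}(j-i)\,h_{ij}$ for adjacent nodes, and $\zeta_{ij}=1$ otherwise. Cases (c), (d) are given in §7. Set
$$g_{ij}(x,y)=\frac{\zeta_{ij}(x,y)}{\zeta_{ji}(y,x)},\qquad \hat\zeta_{ij}=(x-y)^{\delta_{ij}}\zeta_{ij}.$$
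In all cases $\hat\zeta_{ii}$ is holomorphic and nonzero on the diagonal, so $g_{ii}(x,x)=-1$.

Fix $\beta=\sum n_i\alpha_i$, of height $N=\sum n_i$. A tuple $t\in\mathbb G^N$ has $n_i$ entries of *colour* $i$. We omit colour indices. A function evaluated on a set of variables means the product over that set.

Call $t$ *regular* if $\hat\zeta$ is holomorphic and nonzero at $(t_a,t_b)$ for all $a\ne b$. Call it *admissible* if, in addition, all $\lambda(t_a)$ are finite. Equal roots of the same colour are allowed.

**Bethe equations.** Fix twists $\kappa_i\in\mathbb C^\times$. If the roots of each colour are distinct ("simple roots"), the equations are
$$\Phi_a(t):=\lambda(t_a)\prod_{b\ne a}g(t_b,t_a)=\kappa_{\mathrm{colour}(a)}.\tag{1}$$
In general we use as coordinates the coefficients $y_{ik}$ of
$$Q_i(u)=\prod_{a\text{ of colour }i}(u-t_a)=u^{n_i}+\sum_{k<n_i}y_{ik}u^k.$$
Let $P_i(u)=\sum_{k<n_i}P_{ik}u^k$ be the remainder modulo $Q_i(u)$ of
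$$-\lambda_i(u)\prod_b g(t_b,u)-\kappa_i,$$
where $u$ has colour $i$. The map $P=(P_{ik})$ is holomorphic in $y$ on the admissible set, and $P_i(t_a)=\Phi_a-\kappa_i$. A *solution* is an admissible zero of $P$. For simple roots this is (1).

**Transfer matrices.** Let $W$ be a finite-dimensional module, and let $\check R:W\otimes V\to V\otimes W$ be a degree-preserving homomorphism, for example an $R$-matrix. Write $\check R=\mathrm{flip}\circ L$ and $L_0=\langle v_0^*|L|v_0\rangle\in\operatorname{End}W$. Let $\kappa_W$ act on $W_{-\gamma}$ by $\kappa^\gamma$. Put
$$\mathcal T=\operatorname{tr}_W(\kappa_WL),\qquad \tau(t)=\operatorname{tr}_W\Big(\kappa_W\prod_a\psi(t_a)\,L_0\Big).$$
The *poles of $W$* are the finitely many poles of the raising and lowering currents on $W$, given in (5) below. They move with the spectral parameter of $W$.

### 1.3. The result

Put $\nu(t)=\prod_at_a^\epsilon\prod_{a\ne b}\hat\zeta(t_a,t_b)$. This function does not vanish on the admissible set.

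**Theorem 1.** *Let $V$ be an irreducible module. The vectors $B(t)\in V_{-\beta}$ and covectors $C(t)\in V_{-\beta}^*$ defined in §3 are holomorphic in $y$ on the admissible set. They have the following properties.*

**(i)** *If $t$ is a solution and no $t_a$ is a pole of $W$, then $\mathcal TB(t)=\tau(t)B(t)$ and $C(t)\mathcal T=\tau(t)C(t)$.*

**(ii)** *At every solution, $\langle C(t),B(t)\rangle=\nu(t)\det(\partial P/\partial y)$. For simple roots this is*
$$\langle C(t),B(t)\rangle=\prod_a(-t_a^\epsilon)\prod_{a\ne b}\zeta(t_a,t_b)\,\det\Big(\frac{\partial\Phi_a}{\partial t_b}\Big).\tag{2}$$

**(iii)** *Let $A=\bigoplus_p\mathcal O_p/(P)$, summed over the isolated solutions $p$. Define*
$$\operatorname{Res}(a)=\sum_p\operatorname{Res}_p\frac{a\,dy}{\nu\prod P_{ik}},\qquad B[a]=\operatorname{Res}(aB),\qquad C[a]=\operatorname{Res}(aC).$$
*Then*
$$\langle C[a],B[b]\rangle=\operatorname{Res}(ab)\qquad(a,b\in A).\tag{3}$$
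*The map $a\mapsto B[a]$ is injective. It satisfies $\mathcal TB[a]=B[\tau a]$ whenever the roots avoid the poles of $W$. Moreover $B(p)\neq0$ at every isolated solution, and the number of isolated solutions, counted with multiplicity, is at most $\dim V_{-\beta}$.*

To my knowledge, the following are new:

- formula (2) for the Yangians of types $C,D,E,F,G$ and the quantum loop algebras of types $B$ to $G$, apart from low-rank coincidences;
- formula (2) for $U_q(L\mathfrak{gl}(m|n))$, which is left open in [4], and for super Yangians with arbitrary parity sequences;
- part (iii) and the repeated-root formula for general irreducible modules, already in type $A$.

The proofs of (2) and (3) also apply to the Bethe vectors of [4], and so strengthen the main theorem there (Remark 9). We do not treat non-admissible solutions, and we do not claim completeness of the Bethe ansatz.

**Sources of ideas.** Our recursion is the one used by Gautam, Toledano Laredo and Wendlandt for the triangular factor of the $R$-matrix [12], with one tensor factor placed in a Feigin–Odesskii shuffle algebra [13]. Related constructions of Bethe vectors appear in [14, 15]. Reading the Bethe equations as a twisted trace property of a shuffle product comes from [16]. The induction in Proposition 8 is Korepin's [1]. The eigenvalue $\tau$ has the $q$-character form known from [17].

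## 2. Axioms

We use only the following four properties, which are verified in §7.

**(A1)** $H$ is a bialgebra graded by the root lattice. It contains elements $e_{i,r},f_{i,r}$ ($r\in\mathbb K$) of degrees $\alpha_i,-\alpha_i$. A commutative subalgebra $H^0$ of degree zero contains elements $\xi_{i,r}$, elements $T_{i,k}$ ($0\ne k\in\mathbb K$), and invertible elements $K_i$, such that
$$[T_{i,k},e_{j,r}]=\delta_{ij}e_{j,r+k},\qquad [T_{i,k},f_{j,r}]=-\delta_{ij}f_{j,r+k},\qquad [e_{i,r},f_{j,k}]=\delta_{ij}\xi_{i,r+k}.$$
Put $K_i'=K_i-\epsilon\xi_{i,0}$ and
$$\psi_i(u)=K_i+\sum_{r\ge0}\xi_{i,r+\epsilon}u^{-r-1}=K_i'+\sum_{r\ge0}\xi_{i,r}u^{\epsilon-r-1}.$$
Write $e_j[z^r]=e_{j,r}$ and $f_j[z^r]=f_{j,r}$, extended linearly. Then, as series in $u^{-1}$,
$$\psi_i(u)e_{j,r}\psi_i(u)^{-1}=e_j[g_{ij}(u,z)z^r],\qquad \psi_i(u)^{-1}f_{j,r}\psi_i(u)=f_j[g_{ij}(u,z)z^r].$$

**(A2)** $\Delta e_{i,0}=e_{i,0}\otimes1+K_i\otimes e_{i,0}$ and $\Delta f_{i,0}=1\otimes f_{i,0}+f_{i,0}\otimes K_i'$.

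**(A3)** Let $H^+$ and $H^-$ be generated by the $e$'s and the $f$'s, and let $\mathcal N=\bigoplus_{\gamma>0}H^-_{-\gamma}\otimes H^+_\gamma$. Then
$$\Delta T_{i,k}=T_{i,k}\otimes1+1\otimes T_{i,k}+\rho_{i,k},\qquad \rho_{i,k}\in\mathcal N.$$
The component of $\Delta\psi_i(u)$ of bidegree $(0,0)$ is $\psi_i(u)\otimes\psi_i(u)$.

**(A4)** For each $i$ there is an element $\omega_i\in\mathbb G$ of infinite order with the following property. For every $z\in\mathbb G$, some module has $\dim V_{-\alpha_i}=1$, has $\lambda_j$ constant for $j\ne i$, and has $\lambda_i(u)$ proportional to $(u-z\circ\omega_i)/(u-z)$. Here $\circ$ is the group law of $\mathbb G$.

Put $T=\sum_iT_{i,1}$ and $\rho=\sum_i\rho_{i,1}$. The axioms imply $\Delta H^+\subset H\otimes H^+$ and $\Delta H^-\subset H^-\otimes H$. They also imply that $\lambda$ is multiplicative under tensor products. Coassociativity applied to $T$ gives
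$$\rho_{12}+(\Delta\otimes1)\rho=\rho_{23}+(1\otimes\Delta)\rho.\tag{4}$$

**Lemma 2.** *In the module of (A4), $e_{i,r}=z^re_{i,0}\ne0$ on $V_{-\alpha_i}$, and $f_{i,r}=z^rf_{i,0}\neq0$ on $V_0$. The component of $\rho$ of bidegree $(-\alpha_i,\alpha_i)$ is $-f_{i,\epsilon}\otimes e_{i,0}$.*

*Proof.* Drop the index $i$. The element $T$ acts by scalars on $V_0$ and $V_{-\alpha}$. Hence there is $z'$ with $e_{r+1}=z'e_r$ and $f_{r+1}=z'f_r$ on these spaces. Then $\lambda(u)$ can have a pole only at $z'$, and only if $e_0f_0v_0\ne0$. So $z'=z$, and $\xi_rv_0=cz^rv_0$ with $c\ne0$. Since $z$ is arbitrary, the $\xi_r$ are linearly independent.

Write the component of $\rho$ as $\sum c_{rk}f_r\otimes e_k$. The $(0,0)$-component of $\Delta\xi_1=[[\Delta T,\Delta e_0],\Delta f_0]$ is
$$\xi_1\otimes K'+K\otimes\xi_1-\sum c_{rk}\,\xi_r\otimes\xi_k.$$
By (A3) it equals $\xi_1\otimes K+K\otimes\xi_1+(1-\epsilon)\xi_0\otimes\xi_0$. Therefore $\sum c_{rk}\xi_r\otimes\xi_k=-\xi_\epsilon\otimes\xi_0$. ∎

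## 3. Construction of the Bethe vectors

Let $\mathcal S_\beta$ be the space of rational functions of $t$ that are symmetric within each colour. The product
$$(F*G)(t)=\sum_{t=t_{\rm I}\sqcup t_{\rm II}}\zeta(t_{\rm I},t_{\rm II})F(t_{\rm I})G(t_{\rm II})$$
makes $\mathcal S=\prod_\beta\mathcal S_\beta$ an associative algebra. We use the same product for operator-valued functions. Identities between operators on $V$ are read on one weight space at a time.

A symmetric function with at most a simple pole on a diagonal has no pole there. Hence shuffle products preserve holomorphy at regular points.

Multiplication by $p_{i,k}(t)=\sum_{a\text{ of colour }i}t_a^k$ is a derivation of $\mathcal S$. On $\operatorname{End}(V)$-valued functions we use the derivations
$$D_{i,k}=\operatorname{ad}T_{i,k}+p_{i,k}(t),\qquad D=\operatorname{ad}T+|t|,\qquad |t|=\sum_at_a.$$
On components with $\beta\ne0$, $D$ is invertible over the field of rational functions.

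**Proposition 3.** *There is an algebra homomorphism $\pi:H^+\to\mathcal S$ with $\pi(e_{i,r})=t^r\in\mathcal S_{\alpha_i}$. Use it to regard elements of $H\otimes H^+$ as $\operatorname{End}(V)$-valued functions. Let $\mathbf B=\mathbf B_V$ be the unique solution of*
$$\mathbf B_0=1,\qquad D\mathbf B=-\rho*\mathbf B,$$
*and put $\tilde\Delta(x)=\mathbf B^{-1}*\Delta(x)*\mathbf B$ for $x\in H^+$. Then:*

1. *$D_{i,k}\mathbf B=-\rho_{i,k}*\mathbf B$ for all $i,k$.*
2. *$\tilde\Delta(e_{i,r})=e_{i,r}+t^r\psi_i(t)$, where the two terms have shuffle degrees $0$ and $\alpha_i$.*

*Proof.* We work modulo components of height greater than $N$, by induction on $N$. For $N=0$ the map $\pi$ exists. Assume that it exists at level $N$. We prove 1 and 2 at that level, and then construct $\pi$ at level $N+1$. Note that $\pi$ carries $\operatorname{ad}T_{i,k}$ to multiplication by $p_{i,k}$.

*Proof of 1.* Write $D',\rho'$ for $D_{i,k},\rho_{i,k}$. The relation $[\Delta T,\Delta T_{i,k}]=0$ says $D\rho'-D'\rho+[\rho,\rho']=0$. So $E=D'\mathbf B+\rho'*\mathbf B$ satisfies
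$$DE+\rho*E=(D\rho'-D'\rho+[\rho,\rho'])*\mathbf B=0.$$
Since $E_0=0$, we get $E=0$.

*Proof of 2.* By 1, $\tilde\Delta([T_{j,k},x])=D_{j,k}\tilde\Delta(x)$. Hence $X=\tilde\Delta(e_{i,0})$ satisfies
$$D_{j,1}X=0\quad(j\ne i),\qquad (D_{i,2}-D_{i,1}^2)X=0.$$
The first equations kill every component that contains a colour $j\ne i$. The operator in the second equation is polynomial in $t$, with scalar top-degree part $\sum t_a^2-(\sum t_a)^2$. It is therefore invertible when there are at least two variables of colour $i$. Only $X_0=e_{i,0}$ and $X_{\alpha_i}$ remain.

By Lemma 2, $\mathbf B_{\alpha_i}=(t+\operatorname{ad}T)^{-1}f_{i,\epsilon}$. So
$$X_{\alpha_i}=K_i+[e_{i,0},\mathbf B_{\alpha_i}]=\psi_i(t).$$
Applying $D_{i,r}$ gives 2 for $r\neq0$.

*The next level.* Let $x$ be a homogeneous noncommutative polynomial in the $e_{i,r}$, of height $N+1$, that vanishes in $H$. Let $F$ be the corresponding shuffle polynomial. We must show $F=0$.

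Choose a colour $j$ occurring in $x$, and take the module of (A4) for $(j,z)$. Choose $v\in V_{-\alpha_j}$ with $e_{j,r}v=z^rv_0$. By (A1),
$$\psi(t_a)v=\lambda(t_a)\frac{\zeta(z,t_a)}{\zeta(t_a,z)}\,v.$$
Expand $\langle v_0^*,\tilde\Delta(x)v\rangle=0$ using 2. In each term exactly one factor contributes an operator $e_{j,r}$. The currents to its left act on $v_0$, and those to its right act on $v$. The total is $\lambda(t)F(t,z)/\zeta(t,z)$, where $t$ consists of the other $N$ variables. Since $z$ is arbitrary, $F=0$. ∎

**The mirror construction.** Reverse all products and the order of tensor factors, exchange $e$ with $f$ and $K$ with $K'$, and pass to graded dual modules. The same proof gives a homomorphism $\pi':H^-\to\mathcal S^{\rm op}$ with $\pi'(f_{i,r})=s^r$. Apply $\pi'$ to first tensor factors, and define $\mathbf C$ by
$$\mathbf C_0=1,\qquad(\operatorname{ad}T-|s|)\mathbf C=\mathbf C\,\rho,$$
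with the opposite shuffle product in $s$.

The only computation that changes is the one in height one. There we have
$$\mathbf B_{\alpha_i}(t)=\sum_{r\ge0}f_{i,r+\epsilon}t^{-r-1},\qquad \mathbf C_{\alpha_i}(s)=\sum_{r\ge0}e_{i,r}s^{\epsilon-r-1},\tag{5}$$
so that $K_i'+[\mathbf C_{\alpha_i}(s),f_{i,0}]=\psi_i(s)$. Hence
$$\mathbf C\,\Delta(f_{i,r})\,\mathbf C^{-1}=f_{i,r}+s^r\psi_i(s).\tag{6}$$
Every statement about $\mathbf B$ below has a mirror statement about $\mathbf C$, with the same proof.

**Definition.** $B(t)=\mathbf B_\beta(t)v_0$ and $C(s)=v_0^*\mathbf C_\beta(s)$.

For $Y_\hbar(\mathfrak g)$ one has $\rho=-\hbar\sum_{\gamma}\operatorname{ht}(\gamma)\,x_\gamma^-\otimes x_\gamma^+$, summed over the positive roots, with $(x^-_\gamma,x^+_\gamma)=1$ [12]. The anti-involution $e\leftrightarrow f$ exchanges the two recursions. So in this case $\langle C(t),B(t)\rangle$ is the Shapovalov square of $B(t)$.

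## 4. Holomorphy, coproduct and sum formula

**Lemma 4.**

1. *If $W$ is finite-dimensional, then $\mathbf B_W$ is holomorphic at regular points whose coordinates are not poles of $W$.*
2. *If $V$ is irreducible, then $B$ is holomorphic at admissible points.*

*Proof.* We use induction on $N$. It suffices to exclude polar divisors.

1. The case $N=1$ is the definition of the poles of $W$. For $N\ge2$, sum Proposition 3(1) over $i$, for $k=1$ and for $k=2$. The right sides are holomorphic by induction. So a polar divisor would lie both in a hypersurface $\sum t_a=\text{const}$ and in a hypersurface $\sum t_a^2=\text{const}$. This is impossible.

2. Let $b\ne0$ be the leading polar coefficient of $B$ at a generic point of a polar divisor. By Proposition 3(1) and induction, $b$ is an eigenvector of every $T_{i,k}$.

   Apply $\Delta(e_{i,0})*\mathbf B=\mathbf B*(e_{i,0}+\psi_i)$ to $v_0$. This expresses $e_{i,0}B$ through $\lambda$ and Bethe vectors of smaller height, so $e_{i,0}b=0$. Hence all $e_{i,r}$ kill $b$. Since $H=H^-H^0H^+$ in cases (a)–(d), $b$ generates a proper submodule. This is a contradiction. ∎

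**Lemma 5.** *For modules $V_1,V_2$ we have $\mathbf B_{V_1\otimes V_2}=\mathbf B_{V_2}*X$, where*
$$X(t)=\mathbf B_{V_1}(t)\otimes\psi(t)+(\text{terms of positive degree on }V_2).$$

*Proof.* Let $D=\operatorname{ad}(T\otimes1+1\otimes T)+|t|$. By definition and by (4),
$$D\mathbf B_{V_1\otimes V_2}=\mathbf B_{V_1\otimes V_2}\,\rho_{12}-\big(\rho_{23}+(1\otimes\Delta)\rho\big)*\mathbf B_{V_1\otimes V_2}.$$
Therefore $X=\mathbf B_{V_2}^{-1}*\mathbf B_{V_1\otimes V_2}$ satisfies
$$DX-X\rho_{12}=-(1\otimes\tilde\Delta)(\rho)*X.$$
For $\beta\ne0$ the operator on the left is invertible. It preserves the space of operators of nonnegative degree on $V_2$, so its inverse does too. By Proposition 3(2) and induction, $X$ lies in that space.

The part $X^0$ of degree zero on $V_2$ satisfies $DX^0=-(\rho_{13}\,\psi(t))*X^0$, where $\psi(t)$ acts on $V_2$. The unique solution with constant term $1$ is $\mathbf B_{V_1}(t)\otimes\psi(t)$. ∎

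For functions of two sets of variables, define
$$(F\cdot G)(s|t)=\sum\zeta(s_{\rm II},s_{\rm I})\,\zeta(t_{\rm I},t_{\rm II})\,F(s_{\rm I}|t_{\rm I})\,G(s_{\rm II}|t_{\rm II}).$$
Let $\varrho=(\pi'\otimes\pi)(\rho)$. Define $Z$ by $Z_0=1$ and $(|t|-|s|)Z=-\varrho\cdot Z$. Let $\bar Z$ be its inverse for this product. Both have components only in bidegrees $(\beta,\beta)$, and $Z_{\alpha_i}=s^\epsilon/(t-s)$.

For any tuple of functions $\lambda$, put
$$S_\lambda(s|t)=\sum\lambda(s_{\rm I})\lambda(t_{\rm II})\,\Omega,\qquad \Omega=\zeta(s_{\rm II},s_{\rm I})\zeta(t_{\rm I},t_{\rm II})Z(s_{\rm I}|t_{\rm I})\bar Z(s_{\rm II}|t_{\rm II}).\tag{7}$$

**Proposition 6.** *For every module, $\langle C(s),B(t)\rangle=S_\lambda(s|t)$. This function is holomorphic at pairs of admissible points.*

*Proof.* Map $H^-\otimes H\otimes H^+$ to $\operatorname{End}(V)$-valued functions of $(s,t)$, using $\pi'$ and $\pi$. Let $D=-|s|+\operatorname{ad}T+|t|$. By (4),
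$$D(\mathbf C\mathbf B)=\mathbf C(\rho_{12}-\rho_{23})\mathbf B=\mathbf C\big((1\otimes\Delta)\rho-(\Delta\otimes1)\rho\big)\mathbf B.$$
Move the first term through $\mathbf B$ by Proposition 3(2), and the second through $\mathbf C$ by (6). Then $S=\langle v_0^*,\mathbf C\mathbf Bv_0\rangle$ satisfies
$$(|t|-|s|)S=S\cdot(\lambda(t)\varrho)-(\lambda(s)\varrho)\cdot S.\tag{8}$$
This recursion determines $S$ from $S_0=1$. Since $(|t|-|s|)\bar Z=\bar Z\cdot\varrho$, it is solved by $(\lambda(s)Z)\cdot(\lambda(t)\bar Z)$, which is (7).

By (8) and induction, the only possible polar divisor among admissible pairs is $|t|=|s|$. But $S$ is a finite sum of products of a function of $s$ and a function of $t$. So this divisor is not polar. ∎

## 5. From the sum formula to the determinant

This section uses only formula (7), the relation $\bar Z=Z^{-1}$, and the following facts.

> **(∗)** $Z_0=1$ and $Z_{\alpha_i}=s^\epsilon/(t-s)$. There is a multiplicatively closed set $\Lambda$, containing the tuples $\lambda$ of (A4), such that $S_\lambda$ is holomorphic at admissible pairs for all $\lambda\in\Lambda$.

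An equation $s_a=t_b$ always refers to variables of the same colour. The tuples $s',t'$ are $s,t$ with $s_a,t_a$ removed.

**Lemma 7.** *At regular pairs, $Z$ and $\bar Z$ have at most simple poles, located on the divisors $s_a=t_b$, and*
$$\operatorname*{res}_{s_a=t_a}Z(s|t)=-t_a^\epsilon\,\zeta(t_a,s')\,\zeta(t',t_a)\,Z(s'|t').\tag{9}$$
*For arbitrary locally defined holomorphic functions $\lambda_i$, the function $S_\lambda$ is holomorphic at regular pairs. It is jointly holomorphic in any parameters on which $\lambda$ depends holomorphically.*

*Proof.* The case $N=1$ is clear. We use induction on $N\ge2$. Let $\Gamma$ be an irreducible divisor meeting the regular pairs, with local equation $h$. Let $\mu$ be the largest order of a pole along $\Gamma$ among the coefficients $\Omega$ in (7), and suppose $\mu\ge1$.

Fix a generic point of $\Gamma$. For every $\lambda\in\Lambda$ that is finite and nonzero at its coordinates, (∗) gives at that point
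$$\sum\lambda(s_{\rm I})\lambda(t_{\rm II})\,(h^\mu\Omega)=0 .$$

The maps $\lambda\mapsto\lambda(s_{\rm I})\lambda(t_{\rm II})$ are characters of the semigroup of such $\lambda$. Two of them agree only if the coloured multisets $s_{\rm I}\cup t_{\rm II}$ agree. To see this, evaluate them on the tuples of (A4) and compare divisors in $z$. The difference of the two multisets of colour $i$ is then finitely supported and invariant under translation by $\omega_i$. So it is zero.

Distinct characters are linearly independent. Therefore **the sum of $h^\mu\Omega$ vanishes over each class of partitions having the same multiset $s_{\rm I}\cup t_{\rm II}$.**

By induction, the coefficients other than the two extreme ones, $Z(s|t)$ and $\bar Z(s|t)$, have at most simple poles along $\Gamma$.

Suppose $\Gamma$ is not of the form $s_a=t_b$. Then each extreme partition is alone in its class, so $Z$ and $\bar Z$ have poles of order less than $\mu$. This forces $\mu=1$, and so $Z$ and $\bar Z$ have no pole along $\Gamma$.

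Suppose instead, after renumbering, that $\Gamma=\{s_a=t_a\}$. A class is either a single partition, or two partitions that differ by moving both $s_a$ and $t_a$ from part I to part II. The extreme partitions lie in different classes, so again $\mu=1$. The residues cancel within each class. For the class containing $Z(s|t)$, this cancellation is (9), because $\bar Z_{\alpha_i}=-Z_{\alpha_i}$.

The same cancellations remove the pole of $S_\lambda$ along $s_a=t_a$ for every holomorphic $\lambda$. The remaining possible poles are simple ones along $s_a=s_b$ and $t_a=t_b$, and they vanish by symmetry. Thus $S_\lambda$ has no polar divisor, with or without parameters. ∎

Let $G_\lambda(t)$ denote the right side of (2).

**Proposition 8.** *Let $s,t$ be regular with simple roots, and let $\lambda$ be holomorphic near their coordinates. If both satisfy (1), then*
$$S_\lambda(s|t)=\delta_{s,t}\,G_\lambda(t),$$
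*where $s$ and $t$ are compared as coloured sets.*

*Proof.* Renumber so that the coincidences between $s$ and $t$ are exactly $s_a=t_a$ for $a\in M$. We use induction on $N$. The case $N=0$ is trivial.

*Step 1: $M$ is empty.* All $\Omega$ are then finite. Since $g(x,y)g(y,x)=1$, equations (1) give
$$\lambda(s_{\rm I})\lambda(t_{\rm II})=\kappa^\beta g(s_{\rm I},s_{\rm II})\,g(t_{\rm II},t_{\rm I}).$$
Substituting this in (7) reverses both $\zeta$-factors. Hence $S_\lambda=\kappa^\beta(\bar Z\cdot Z)_\beta=0$.

*Step 2: dependence on derivatives.* Put $h=\prod_{a\in M}(s_a-t_a)$. By Lemma 7 each $h\Omega$ is holomorphic near the given point. At that point,
$$S_\lambda=\sum\Big(\prod_{a\in M}\partial_{s_a}\Big)\big(\lambda(s_{\rm I})\lambda(t_{\rm II})\,h\Omega\big).$$
So $S_\lambda$ depends only on the values of $\lambda$ and on the derivatives $X_a=\lambda'(t_a)$, $a\in M$. It is affine in each $X_a$.

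The coefficient of $X_a$ comes from the residues at $s_a=t_a$ of the terms with $s_a\in s_{\rm I}$ and $t_a\in t_{\rm I}$. By (9), such a residue is
$$\operatorname*{res}_{s_a=t_a}\Omega=-t_a^\epsilon\,\zeta(s',t_a)\zeta(t',t_a)\;g(t_a,s'_{\rm I})\,g(t_a,t_{\rm II})\;\Omega',$$
where $\Omega'$ is the coefficient of the induced partition of $(s',t')$. Put $\lambda^{(a)}(x)=\lambda(x)g(t_a,x)$. Then
$$\frac{\partial S_\lambda(s|t)}{\partial X_a}=-t_a^\epsilon\,\zeta(s',t_a)\zeta(t',t_a)\,S_{\lambda^{(a)}}(s'|t').$$

In the matrix $(\partial\Phi_b/\partial t_c)$, the variable $X_a$ occurs only in the entry $(a,a)$, with coefficient $g(t',t_a)$. The complementary minor is the Jacobian for $\lambda^{(a)}$ and $t'$. Hence
$$\frac{\partial G_\lambda(t)}{\partial X_a}=-t_a^\epsilon\,\zeta(t',t_a)^2\,G_{\lambda^{(a)}}(t').$$
Both $s'$ and $t'$ satisfy (1) for $\lambda^{(a)}$. By induction, $S_\lambda-\delta_{s,t}G_\lambda$ is independent of all the $X_a$. It remains to show that it vanishes for one choice of them.

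*Step 3: a convenient choice.* Let $s(\eta)$ be obtained from $s$ by adding $\eta$ to $s_a$ for all $a\in M$. Define $\lambda_\eta$ locally by requiring that both $s(\eta)$ and $t$ satisfy (1). Take it affine near each $t_a$ with $a\in M$, and constant near the other coordinates.

For $a\in M$, the two prescribed values agree at $\eta=0$. So the slopes, and hence $\lambda_\eta$, are holomorphic at $\eta=0$. The limit $\lambda_0$ has the same values as $\lambda$ on $s$ and $t$.

By Step 1, $S_{\lambda_\eta}(s(\eta)|t)=0$ for small $\eta\neq0$. By Lemma 7, $S_{\lambda_0}(s|t)=0$.

If $s=t$, we also have $\Phi^{\lambda_\eta}(t+\eta\mathbf 1)=\Phi^{\lambda_\eta}(t)$, where $\mathbf 1=(1,\dots,1)$. Divide the difference by $\eta$ and let $\eta\to0$. The Jacobian matrix for $\lambda_0$ then kills $\mathbf 1$, so $G_{\lambda_0}(t)=0$ as well. ∎

## 6. Proof of Theorem 1

Holomorphy is Lemma 4(2) and its mirror. All three parts use the following deformation. For small polynomials $w_i(u)$ of degree less than $n_i$, put
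$$\lambda_{w,i}(u)=\frac{\kappa_i\,\lambda_i(u)}{\kappa_i+w_i(u)}.$$
For $t_a$ of colour $i$ we have
$$\Phi_a^{\lambda_w}-\kappa_i=\frac{\kappa_i}{\kappa_i+w_i(t_a)}\,(P_i-w_i)(t_a).\tag{10}$$
So a point with simple roots solves (1) for $\lambda_w$ exactly when $P=w$ at that point.

### Proof of (ii)

Put $J=\det(\partial P/\partial y)$ and $c_w(t)=\prod_a\kappa/(\kappa+w(t_a))$. At a point with simple roots and $P=w$, differentiating (10) and the identity $Q_i(t_a)=0$ gives
$$d\Phi^{\lambda_w}_a=\frac{\kappa_i}{\kappa_i+w_i(t_a)}\sum_kt_a^k\,dP_{ik},\qquad \sum_kt_a^k\,dy_{ik}=-Q_i'(t_a)\,dt_a.$$
The Vandermonde determinants cancel, so
$$\det(\partial\Phi^{\lambda_w}/\partial t)=c_w\,J\prod_a(-Q'(t_a)).$$
By Proposition 8,
$$S_{\lambda_w}(s|t)=\delta_{s,t}\,c_w(t)\,\nu(t)\,J(t)\tag{11}$$
whenever $s,t$ have simple roots and $P(s)=P(t)=w$.

Let $s=t$ tend to a given solution through points with simple roots, and take $w=P(t)\to0$. By Lemma 7 we may pass to the limit in (11). With Proposition 6, this proves (ii).

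### Proof of (i)

We prove the stronger statement that, near a solution,
$$\mathcal TB\equiv\tau B\pmod{(P)}.\tag{12}$$
Write $F^\lambda(t)=\lambda(t)F(t)$. This is an automorphism of the shuffle product.

Let $x\in W$ be homogeneous. Operators of positive degree kill $v_0$, so Lemma 5 gives
$$\mathbf B_{W\otimes V}(x\otimes v_0)=(\mathbf B_V*\mathbf B_W^\lambda)(x\otimes v_0).$$
By uniqueness in the defining recursion, $\check R\,\mathbf B_{W\otimes V}=\mathbf B_{V\otimes W}\check R$. Also, $\check R(x\otimes v_0)$ equals $v_0\otimes L_0x$ plus terms of higher degree in $W$.

Regard $B$ as the map $x\mapsto x\otimes B$. Put $F=(LB)*\mathbf B_W^\lambda$, which has values in $\operatorname{End}(W)\otimes V$, and put $E=\mathbf B_W^{-1}$. The preceding facts and Lemma 5 for $V\otimes W$ give
$$LB=F*E^\lambda,\qquad E*F=\psi(t)L_0\otimes B(t)+(\text{terms of positive degree on }W).$$
Taking traces,
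$$\mathcal TB=\operatorname{tr}_W(\kappa_W\,F*E^\lambda),\qquad \tau B=\operatorname{tr}_W(\kappa_W\,E*F).$$

By Lemma 4, $E$ and $F$ are holomorphic near the solution and its subtuples. Keep them fixed, and consider the holomorphic function
$$U(w,t)=\operatorname{tr}_W\big(\kappa_W(F*E^{\lambda_w}-E*F)\big).$$
Suppose $t$ has simple roots and $w=P(t)$. If $t_{\rm II}$ has degree $\gamma$, the Bethe equations give
$$\lambda_w(t_{\rm II})\,\zeta(t_{\rm I},t_{\rm II})=\kappa^\gamma\zeta(t_{\rm II},t_{\rm I}).$$
Since $E_\gamma$ has degree $-\gamma$, we also have $\kappa^\gamma E_\gamma\kappa_W=\kappa_WE_\gamma$. Cyclicity of the trace now gives $U(P(t),t)=0$.

By continuity this holds for all nearby $t$. Hence $U(0,t)=U(0,t)-U(P(t),t)$ lies in the ideal $(P)$. This is (12). The statement for $C$ is its mirror.

### Proof of (iii)

We use three standard properties of the residue at an isolated zero [18, Ch. 5]:

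- It is an integral over a cycle $|P_{ik}|=\delta$, and it vanishes on the ideal $(P)$.
- If $P$ is replaced by $P-w$ for a small regular value $w$, the integral becomes the sum, over the nearby points with $P=w$, of the numerator divided by $J$.
- The form $\operatorname{Res}(ab)$ is nondegenerate on the local algebra (local duality).

The map $P$ is finite near each isolated solution. So for generic small $w$, all nearby points with $P=w$ have simple roots and $J\ne0$. Summing (11) over these points gives
$$\sum_{s,t}\frac{a(s)\,b(t)\,S_{\lambda_w}(s|t)}{\nu(s)J(s)\,\nu(t)J(t)}=\sum_t\frac{a(t)\,b(t)\,c_w(t)}{\nu(t)J(t)}.$$
Write both sides as integrals and let $w\to0$, using Lemma 7. This gives (3).

By local duality, (3) implies that $a\mapsto B[a]$ is injective. This gives the bound on the number of solutions. The identity $\mathcal TB[a]=B[\tau a]$ follows from (12).

Finally, local duality gives an element $a\ne0$ with $\operatorname{Res}(ab)=b(p)$ for all $b$. Then $B(p)=B[a]\ne0$. ∎

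**Remark 9 (the Bethe vectors of [4]).** We do not need to identify our off-shell vectors with those of [4], because the proofs of (ii) and (3) use only (7) and (∗).

In the notation of [4], take $\zeta_{ii}=\gamma_i$, $\zeta_{i+1,i}=1/f_{[i+1]}$, and all other $\zeta_{ij}=1$. After division by $\prod_ic_{[i+1]}^{n_i}$, the sum formula of [4] has the form (7). Its two highest coefficients are mutually inverse, because scalar products vanish in the trivial representation.

Condition (∗) holds as well. A scalar product has no polar divisor involving both $s$ and $t$. The recursion for the highest coefficient in [4, App. B], together with its symmetry, excludes the other poles at admissible points.

With $\kappa_m=(-1)^{n_m-1}$ and all other $\kappa_i=1$, formula (2) is Theorem 4.1 of [4]. The repeated-root formula and (3) therefore hold for those vectors too, with the same normalizing constant.

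## 7. Verification of the axioms

We use the following observation. Let $d(u)$ be a series with coefficients in $H^0$ and constant term $1$, such that the coefficients of $\log d(u)$ normalize $H^\pm$ under the commutator. Suppose
$$\Delta d(u)=(1\otimes d(u))\,\Theta(u)\,(d(u)\otimes1),\qquad\Theta-1\text{ having coefficients in }\mathcal N.\tag{13}$$
Then the Baker–Campbell–Hausdorff formula shows that every coefficient of $\log d(u)$ is primitive modulo $\mathcal N$.

### (a) Yangians

In the conventions of [12], take $e_{i,r}=x^+_{i,r}$, $f_{i,r}=\hbar x^-_{i,r}$ and $K_i=1$. Let $\psi_i(u)$ be the usual Cartan current.

The coefficient of $u^{-k-1}$ in $\log g_{ij}(u,z)$ is $\hbar(\alpha_i,\alpha_j)z^k$ plus lower powers of $z$. So suitable linear combinations of the coefficients of the $\log\psi_j(u)$ give the $T_{i,k}$. Then (A1) and (A2) are standard relations. The fundamental representations give (A4) [19, Ch. 12].

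For (A3), put $H^{\ge}=H^+H^0\cong H^+\otimes H^0$ and $H^{\le}=H^-H^0$. The standard coproduct estimate [20] states that $\Delta\psi_i-\psi_i\otimes\psi_i$ has coefficients in $\bigoplus_{\gamma>0}H^\le_{-\gamma}\otimes H^\ge_\gamma$. Taking logarithms, $\rho_{i,k}$ lies in the same space.

Let $\delta:H^\ge\to H\otimes H^0$ be $\Delta$ followed by projection of the second factor to degree zero. It is an algebra homomorphism, with $\delta(e_{i,r})=e_{i,r}\otimes1$ and $\delta\psi_i=\psi_i\otimes\psi_i$. By the decomposition $H^\ge\cong H^+\otimes H^0$, we have $\delta(x)=x\otimes1$ exactly when $x\in H^+$.

Identity (4) also holds for $\rho_{i,k}$. Projecting its third factor to degree zero gives $(1\otimes\delta)\rho_{i,k}=\rho_{i,k}\otimes1$. So the second factors of $\rho_{i,k}$ lie in $H^+$. Symmetrically, the first factors lie in $H^-$. This proves (A3); compare [21].

### (b) Quantum loop algebras

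In the conventions of [22], take
$$e_{i,r}=x^+_{i,r},\qquad f_{i,r}=(q_i-q_i^{-1})x^-_{i,r},\qquad \psi_i(u)=\phi_i^+(u^{-1}),\qquad K_i=k_i.$$
Then $K_i'=k_i^{-1}$. The quantum Cartan matrix is invertible at every $q^k$ with $k\neq0$. So the $T_{i,k}$ exist as linear combinations of the Cartan modes $h_{j,k}$. Again (A1) and (A2) are standard, and the fundamental representations give (A4).

The series $\exp\big(\sum_{k>0}T_{i,\pm k}z^{\pm k}/k\big)$ are the $T$-series. Zhang's factorization theorem states that they satisfy (13); see [21, §9] and, for both signs, [23, Thm. 2.3]. This gives the first assertion of (A3). The second follows because the coefficients of $\log(K_i^{-1}\psi_i)$ are linear combinations of the $T_{j,k}$.

### (c), (d) The superalgebras

We first verify the axioms with supercommutators and graded tensor products, and then remove the signs.

Let $\vartheta_a=\pm1$ be the parity sequence, and let $p_i\in\{0,1\}$ be the parity of $\alpha_i$. In cases (c) and (d) put, respectively,
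$$\varphi_a(x,y)=\frac{x-y-\vartheta_a}{x-y},\qquad \varphi_a(x,y)=\frac{q^{-\vartheta_a}x-q^{\vartheta_a}y}{x-y}.$$
Take the Gauss decomposition $\mathsf L=\mathsf F\mathsf D\mathsf E$ of the RTT generating matrix, with $\mathsf D=\operatorname{diag}(d_a(u))$. In case (d) do this for both generating matrices.

Let $e_{i,r},f_{i,r}$ be the modes of the resulting Drinfeld currents, and let $\psi_i=d_i^{-1}d_{i+1}$. The Drinfeld relations are given in [24] for (c) and in [25, §3.1] for (d). After rescaling $f_i$, they say the following:

- The $d_a$ commute with each other, and $[e_{i,r},f_{j,k}]$ is as in (A1).
- Conjugation by $d_i(u)$ multiplies $e_i[\,\cdot\,]$ by $\varphi_i(u,z)^{-1}$, and conjugation by $d_{i+1}(u)$ multiplies it by $\varphi_{i+1}(z,u)^{-1}$.
- The other $d_a$ commute with $e_i$. The inverse factors occur for $f_i$.

A triangular elimination in $a$ and in the degree in $z$ produces the $T_{i,k}$ from the coefficients of the $\log d_a$. Here $d_a$ is first divided by its group-like constant term. This gives (A1).

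We use the coproduct $\Delta\mathsf L=\mathsf L^{(2)}\mathsf L^{(1)}$, where superscripts indicate tensor factors. It gives (A2). For $a<j$, the RTT relation expresses $\mathsf E_{a,j+1}$ as a $q$-supercommutator of $\mathsf E_{aj}$ with $e_{j,0}$, with $q=1$ in case (c). So $\mathsf E$ has coefficients in $H^+$. Likewise $\mathsf F$ has coefficients in $H^-$.

Decompose $\mathsf E^{(2)}\mathsf F^{(1)}=\mathsf F'\mathsf D'\mathsf E'$ over $H^-\otimes H^+$. The entries of $\mathsf D'$ have total degree zero, so $\mathsf D'-1$ has coefficients in $\mathcal N$. Uniqueness of the Gauss decomposition gives $\Delta\mathsf D=\mathsf D^{(2)}\mathsf D'\mathsf D^{(1)}$. After the constant terms are removed this is (13), and (A3) follows.

For (A4), take the irreducible evaluation modules of highest weight $(\vartheta_1,\dots,\vartheta_i,0,\dots,0)$, with arbitrary evaluation point. They need not be finite-dimensional.

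**Removing the signs.** Adjoin a group-like involution $\sigma$ with $\sigma x\sigma=(-1)^{|x|}x$. Replace the graded coproduct $\sum x'\otimes x''$ by $\sum x'\sigma^{|x''|}\otimes x''$, and let $\sigma$ fix $v_0$. This gives an ordinary bialgebra with the same modules and tensor products.

Multiply $f_{i,r},\xi_{i,r},K_i$ on the right by $\sigma^{p_i}$. Then (A1)–(A4) hold as stated, with $g_{ij}$ multiplied by $(-1)^{p_ip_j}$. The resulting $g_{ij}$ come from
$$\zeta_{ii}=\begin{cases}\varphi_i(x,y),&p_i=0,\\ (x-y)^{-1},&p_i=1,\end{cases}\qquad \zeta_{i+1,i}(x,y)=\varphi_{i+1}(y,x),\qquad \zeta_{ij}=(-1)^{p_ip_j}\quad(i<j),$$
with $\zeta_{ij}=1$ for $i>j+1$.

On $V_{-\beta}$, the operator $\mathcal T$ is the usual supertrace transfer matrix with twists $(-1)^{p_i(p(\beta)+1)}\kappa_i$, where $p(\beta)=\sum_jn_jp_j$. This completes the verification in all four cases.
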